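\documentclass[a4paper,11pt,parskip=half,abstracton]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pcore}{\operatorname{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
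\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bC}{\mathbf{C}}

\title{Equality in Brauer's $k(B)$-Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle
\begin{abstract}\noindent
Let $B$ be a $p$-block of a finite group with defect group $D$, where $p$ is odd. We prove that $k(B)\le\frac{16}{27}|D|$ if $D$ is non-abelian. The constant is best possible. This gives the strong form of Brauer's $k(B)$-Conjecture for odd primes. We also determine all blocks with $k(B)=|D|$. To this end we settle the case of equality in the $k(GV)$-Problem for every prime: apart from Singer cycles, only three irreducible linear groups occur. The results on blocks of arbitrary groups depend on the classification of the finite simple groups and on the recent proof of the blockwise Alperin Weight Conjecture.
\end{abstract}

\section{Introduction}

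\emph{Brauer's $k(B)$-Conjecture}~\cite{Brauer} predicts that a $p$-block $B$ with defect group $D$ has at most $|D|$ irreducible characters. For $p$-solvable groups it comes down to the \emph{$k(GV)$-Problem}~\cite{Nagao}, whose solution is presented in \cite{Schmid}. Sambale~\cite{Sambale} carried the result over to $\pi$-blocks of $\pi$-separable groups. For arbitrary groups one has the quadratic bound of Brauer and Feit~\cite{BF}. Malle~\cite{Malle} ruled out quasisimple groups as minimal counterexamples for $p\ge5$, but a reduction to these groups was missing.

The conjecture raises two questions about its sharpness. The first is whether $k(B)<|D|$ whenever $D$ is non-abelian. This was shown by Robinson~\cite{Robinson} for $p$-solvable groups and by Sambale~\cite{Sambale} for $\pi$-separable groups. For all blocks it is the \emph{strong form} of the conjecture stated in \cite{Malle}. The second question asks which blocks with abelian defect groups attain the bound. It has been open even in the setting of the $k(GV)$-Problem (see \cite[Chapter~12]{Schmid} for partial results).

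We answer both questions for odd $p$, and the second one for all $p$. Consider the affine groups
\begin{equation}\label{list}
\operatorname{AGL}(1,q)\ \ (q\ge3),\qquad \operatorname{A\Gamma L}(1,8),\qquad \operatorname{A\Gamma L}(1,9),\qquad \FF_3^2\rtimes D_8 .
\end{equation}
Each of them has as many conjugacy classes as translations. We call a faithful action of $A$ on $N$ \emph{extremal} if $N\rtimes A$ is a direct product of an abelian subgroup of $N$ and groups from \eqref{list}, whose translation subgroups lie in $N$. We prove that a coprime action satisfies $k(N\rtimes A)=|N|$ only if it is extremal (Theorem~\ref{equal}). For odd $p$ and non-abelian $D$ we show that
\[k(B)\le\tfrac{16}{27}|D|\]
(Theorem~\ref{main}), with equality for $3^{1+2}_+\rtimes Q_8$. Consequently, for odd $p$ we have $k(B)\le|D|$, and equality holds precisely when $D$ is abelian, the inertial quotient acts extremally on $D$ and the K\"ulshammer--Puig class is trivial (Corollary~\ref{final}). Brauer's inequality is needed in the induction and is proved along the way. We do not treat $2$-blocks with non-abelian defect groups.

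Our main tool is a square root of Kn\"orr's generalized character $h\mapsto|V:\C_V(h)|$ from \cite{Knoerr}. Gow, Robinson and Thompson obtained such roots from Weil characters when $V$ is self-dual (see \cite{RT,Schmid}). We use instead the products of Gauss sums which occur in Kondo's work~\cite{Kondo} on $\GL(n,q)$. In the case of equality, Stickelberger's congruence forces the group to be generated by Singer cycles of subspaces. To pass to arbitrary blocks we use the blockwise Alperin Weight Conjecture, proved in the preprint \cite{AWC}, in the form worked out by Kessar, Linckelmann, Lynd and Semeraro~\cite{KLLS}. Sections~2 and~3 are independent of \cite{AWC}.

\section{Counting blocks with Gauss sums}

Let $p$ be a prime and $\zeta:=e^{2\pi i/p}$. We fix a prime ideal $\fp$ above $p$ in a sufficiently large cyclotomic field in which $1-\zeta\notin\fp^2$. In larger fields, congruences modulo $\fp$ refer to a prime above $\fp$. The set of $p$-regular elements of $H$ is denoted by $H^0$, and $[\alpha,\beta]^0$ is the part of the inner product $[\alpha,\beta]$ coming from $H^0$. We often use Gallagher's inequalities \cite{Gallagher}: for $N\unlhd G$, at most $k(G_\theta/N)$ irreducible characters lie over $\theta\in\Irr(N)$, and $k(G)\le k(N)k(G/N)$.

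A $p'$-element $h\ne1$ of $\GL(V)$ is called a \emph{Singer element} if $\langle h\rangle$ is transitive on the non-zero vectors of its \emph{support} $[V,h]$.

\begin{Lem}\label{gauss}
Let $H$ act on a finite abelian $p$-group $A$, and let $V:=\bigoplus_iA^{p^i}/A^{p^{i+1}}$. There is a $\mathbb{Z}[\zeta]$-linear combination $\psi$ of characters of $H$ such that the following holds for $h\in H$ with $p'$-part $x$.
\begin{enumerate}[(i)]
\item All Galois conjugates of $\psi(h)$ have absolute value $|A:\C_A(x)|^{1/2}$.
\item If $x$ acts trivially, then $\psi(h)=1$. Otherwise $\psi(h)\in\fp$, and even $\psi(h)\in\fp^2$ unless $x$ induces a Singer element on $V$.
\item If $H$ acts on $V$ with determinant $1$, then $\psi$ is a generalized character.
\end{enumerate}
\end{Lem}
\begin{proof}
We have $|\C_A(x)|=|\C_V(x)|$, and $h\mapsto\phi(x)$ is a generalized character for every Brauer character $\phi$. So it suffices to construct a suitable $\mathbb{Z}[\zeta]$-combination $\gamma$ of Brauer characters of $\GL(V)=\GL(n,p)$.

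Let $\iota$ be the lift of roots of unity inverse to reduction modulo $\fp$. Choose generators $g_c$ of the groups $\FF_{p^c}^\times$ which are compatible with the norm maps. For $t\in\FF_{p^c}^\times$ consider the Gauss sum
\[\gamma_c(t):=-\sum_{j\bmod p^c-1}\iota(t)^j\zeta^{\Tr(g_c^j)}.\]
Then $\gamma_c(1)=1$, $\gamma_c(t^p)=\gamma_c(t)$ and $|\gamma_c(t)|^2=p^c$ for $t\ne1$. The Hasse--Davenport relation gives $\gamma_{cm}(t)=\gamma_c(t)^m$. The maximal tori of $\GL(n,p)$ are $T_w=\prod\FF_{p^{c_i}}^\times$, where $w\in\mathfrak{S}_n$ has cycle lengths $c_i$. For $x=(t_i)\in T_w$ we put $\gamma(x):=\prod\gamma_{c_i}(t_i)$. This depends only on the eigenvalues of $x$, and (i) holds. For $t\ne1$ we have
\[\gamma_c(t)\equiv(1-\zeta)\sum_j\iota(t)^j\Tr(g_c^j)\pmod{\fp^2}.\]
The last sum vanishes modulo $\fp$ unless $t=g_c^{-p^i}$ for some $i$. This gives (ii). The Galois automorphism $\zeta\mapsto\zeta^{g_1^i}$ which fixes the roots of unity of $p'$-order multiplies $\gamma$ by $\iota(\det)^{-i}$. Hence (iii) follows once $\gamma$ is shown to be a $\mathbb{Z}[\zeta]$-combination of Brauer characters.

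By \cite{Lusztig}, every projective character of $\GL(n,p)$ is the product of the Steinberg character $\mathrm{St}$ with a generalized Brauer character. The latter is an integral combination of monomial symmetric functions $m_\mu$ in the lifted eigenvalues. So we must show that $[\gamma,\mathrm{St}\,m_\mu]\in\mathbb{Z}[\zeta]$. The expansion of $\mathrm{St}$ into Deligne--Lusztig characters gives
\[[\gamma,\mathrm{St}\,m_\mu]=\frac{1}{n!}\sum_{w\in\mathfrak{S}_n}\operatorname{sgn}(w)[\gamma,m_\mu]_{T_w}.\]
For a word $u=u_1\ldots u_c$ of non-negative integers put $j(u):=\sum u_ip^{i-1}$, $a(u):=\zeta^{\Tr(g_c^{j(u)})}$ and $X_u:=X_{u_1}\cdots X_{u_c}$. The average of $\gamma_c(t)\iota(t)^{-j(u)}$ over $t\in\FF_{p^c}^\times$ is $-a(u)$. By the exponential formula, $(-1)^n[\gamma,\mathrm{St}\,m_\mu]$ is the coefficient of $X_{\mu_1}\cdots X_{\mu_n}$ in
\[\exp\Bigl(\sum_{c\ge1}\frac1c\sum_{u\text{ of length }c}a(u)X_u\Bigr).\]
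Now $a(u)$ is invariant under rotation of $u$, and $a(u^m)=a(u)^m$ by the choice of the $g_c$. Thus the series equals $\prod(1-a(u)X_u)^{-1}$, where $u$ runs through the primitive words up to rotation. Its coefficients lie in $\mathbb{Z}[\zeta]$.
\end{proof}

If $a\ne0$ is a cyclotomic integer, then the Galois average of $|a|^2$ is at least $1$. By Kronecker's theorem, equality holds only for roots of unity.

\begin{Lem}\label{matrix}
Let $H$ be a $p'$-group acting faithfully on $A$, and let $G:=A\rtimes H$. For $\chi\in\Irr(G)$ and $\phi\in\Irr(H)$ put $a_{\chi\phi}:=[\psi\chi_H,\phi]\in\mathbb{Z}[\zeta]$. Then
\[a_{\chi\phi}\equiv\frac{\chi(1)\phi(1)}{|H|}\not\equiv0\pmod\fp,\qquad\sum_\chi a_{\chi\phi}\overline{a_{\chi\phi'}}=|A|\delta_{\phi\phi'}.\]
In particular $k(G)\le|A|$, and equality holds only if all $a_{\chi\phi}$ are roots of unity.
\end{Lem}
\begin{proof}
The congruence follows from Lemma~\ref{gauss}(ii) and It\^o's theorem. The second formula follows from the second orthogonality relation, because $|\psi(h)|^2|\C_G(h)|=|A||\C_H(h)|$ for $h\in H$. For the last claim take Galois averages.
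\end{proof}

The next result is a version for groups of order divisible by $p$.

\begin{Prop}\label{blocks}
Let $K\unlhd H$ and let $e$ be an $H$-invariant block of $K$. Suppose that $H/K$ acts on a finite abelian $p$-group $A$ such that no non-trivial $p'$-element acts trivially. Consider the pairs $(a,\beta)$ where $a\in A$ and $\beta$ is a block of $H_a$ covering $e$.
\begin{enumerate}[(i)]
\item There are at most $|A|$ conjugacy classes of such pairs.
\item If $K$ is a central $p'$-subgroup and $|H|_p=p$, then at most $(1-1/p)|A|$ of these classes have $\beta$ of defect zero.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $\xi\in\Irr(e)$ have height zero. Since $e$ is invariant, there is $\theta\in\Irr(H)$ lying over $e$ with $\theta(1)_p=\xi(1)_p$ (see \cite[Chapter~9]{Navarro}). Put $z_0:=\sum_{x\in K^0}\theta(x^{-1})x$. For $\eta\in\Irr(e)$, the residue of $|K|[\xi,\eta]^0/\eta(1)$ modulo $\fp$ is a non-zero constant $u$, independent of $\eta$ (see \cite[Chapter~3]{Navarro}). Decomposing $\theta_K$, we obtain $\omega_\xi(z_0)\equiv u\,\theta(1)/\xi(1)\not\equiv0$.

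Let $(a,\beta)$ be a pair and $\chi\in\Irr(\beta)$. The element $z:=\sum_{x\in H_a^0}(\psi\theta)(x^{-1})x$ is congruent to $z_0$ modulo $\fp$. Hence $\omega_\chi(z)\ne0$. By block orthogonality, the restriction of $\psi\theta$ to $H_a$ has a non-zero coefficient at some character of $\beta$. So the number of choices for $\beta$ is at most the Galois average of $[\psi\theta,\psi\theta]_{H_a}$. Summing over representatives $a$ of the orbits gives
\[\sum_a[\psi\theta,\psi\theta]_{H_a}=\frac1{|H|}\sum_{h\in H}|\C_A(h)|\,|A:\C_A(h_{p'})|\,|\theta(h)|^2\le|A|,\]
and the same holds for all Galois conjugates. This proves (i).

Characters of defect zero vanish on $p$-singular elements. So in (ii) we may restrict the sum to $H^0$ and obtain the bound $|A|[\theta,\theta]^0$. Here $p[\theta,\theta]^0$ is an integer. It is less than $p$, because $\theta$ has $p'$-degree and so does not vanish on elements of order $p$.
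\end{proof}

\section{Equality in the $k(GV)$-Problem}

We begin with an argument in the spirit of the theory of Jordan groups.

\begin{Lem}\label{singer}
Let $H\le\GL(V)$ be a $p'$-group generated by Singer elements. Then $V=V_0\oplus\ldots\oplus V_r$ and $H=H_1\times\ldots\times H_r$, where $H_i$ is generated by Singer elements and acts trivially on $V_j$ for $j\ne i$. Moreover, either $H_i$ is transitive on $V_i\setminus\{0\}$, or $|V_i|=9$ and $H_i\cong D_8$.
\end{Lem}
\begin{proof}
Join two Singer elements if one acts non-trivially on the support of the other. By Maschke's theorem this relation is symmetric, and elements which are not joined commute. The connected components generate the groups $H_i$, with $V_i=[V,H_i]$. So we may assume that there is a single component. We start with an element of largest support and add the other elements one at a time, keeping the set connected. Each group $\Gamma$ obtained in this way is irreducible on $[V,\Gamma]$.

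Suppose that all supports have size $3$. Then the dimension of $[V,\Gamma]$ grows by at most $1$ in each step. Dimension $3$ cannot occur, since $\Gamma$ contains a reflection, is therefore absolutely irreducible, and has order prime to $3$. In dimension $2$ we get $\Gamma\cong D_8$.

In the remaining case we show by induction that $\Gamma$ is transitive on the non-zero vectors of $[V,\Gamma]$. Let $\Gamma=\langle\Gamma_1,h\rangle$, $M:=[V,\Gamma_1]$ and $N:=[V,h]$. We may assume that $N\not\subseteq M$ and $V=M+N$. Put $M':=\C_V(\Gamma_1)$ and $N':=\C_V(h)$. Then $M'\cap N'=0$, $N\not\subseteq M'$ and $M\not\subseteq N'$. If $|M|=4$, then $\Gamma$ is a non-abelian irreducible subgroup of odd order of $\GL(3,2)$ or of $\GL(4,2)\cong\mathfrak{A}_8$. This forces $|V|=8$ and $|\Gamma|=21$, and $\Gamma$ is transitive. Hence let $|M|\ge5$.

We call the cosets of $M$ \emph{rows}, the cosets of $N$ \emph{columns}, and the vectors outside $M'\cup N'$ \emph{good}. Each row contains one vector of $M'$, and its other vectors form a $\Gamma_1$-orbit. The same holds for columns, $N'$ and $\langle h\rangle$. A column contains at least $|N|-|N|/p-1\ge1$ good vectors. So every non-zero vector of $M'$ is conjugate to a good one. It now suffices to connect all rows, where two rows are adjacent if they contain good vectors in a common column.

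If $|M\cap N|\ge3$, then each row meets each column in a good vector. If $|M\cap N|=2$, then for each row this fails in at most one of the $|M|/2\ge4$ columns. Now let $M\cap N=0$. There are $|M|$ columns, and a row contains at most $b+1$ vectors which are not good, where $b:=|M\cap N'|\le|M|/p$. If $2b+2<|M|$, any two rows are adjacent. Otherwise $p=2$ and $b=|M|/2$. Then $N'$ meets only two of the $|N|\ge4$ rows. A row which misses $N'$ is adjacent to every row, because $b+2<|M|$.
\end{proof}

\begin{Thm}\label{equal}
Let $N$ be a finite group and $H\le\Aut(N)$ with $(|N|,|H|)=1$. Then $k(N\rtimes H)=|N|$ if and only if the action is extremal.
\end{Thm}
\begin{proof}
Extremal actions give equality. Suppose conversely that $k(NH)=|N|$. Then $N$ is abelian by \cite[Lemma~5]{Sambale}.

Assume first that $N$ is a $p$-group, and define $V$ and $\psi$ as in Lemma~\ref{gauss}. The matrix $(a_{\chi\phi})$ with $\chi,\phi\in\Irr(H)$ describes multiplication by $\psi$, so it is invertible. By Lemma~\ref{matrix} its entries have the form $\pm\zeta^j$. These roots of unity are distinct modulo $\fp^2$. Let $H_0\unlhd H$ be generated by the Singer elements, and let $\phi\in\Irr(H/H_0)$. By Lemma~\ref{gauss}(ii),
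\[a_{\chi\phi}-\phi(1)a_{\chi1}=\frac1{|H|}\sum_{h\notin H_0}\psi(h)\chi(h)\bigl(\overline{\phi(h)}-\phi(1)\bigr)\equiv0\pmod{\fp^2}.\]
Hence $a_{\chi\phi}/a_{\chi1}$ does not depend on $\chi$, and invertibility gives $\phi=1$. Thus $H=H_0$ and Lemma~\ref{singer} applies. The non-trivial constituents of $V$ occur only once. Since every layer of $N$ is a quotient of the preceding one, $[N,H]$ is elementary abelian. So $NH=\C_N(H)\times V_1H_1\times\ldots\times V_rH_r$, and we may assume that $N=V$ and that $H$ is transitive on $V\setminus\{0\}$.

By the theorems of Huppert and Hering (see \cite[Appendix~1]{Liebeck}), a transitive $p'$-group satisfies one of the following.
\begin{itemize}
\item $\dim V=2$, $p\ge5$ and $H$ is non-abelian. Then $H$ has an irreducible character $\phi$ of degree $2$. But $a_{1\phi}\equiv\phi(1)a_{11}\pmod\fp$ implies $\phi(1)\equiv\pm1\pmod p$, a contradiction.
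\item $|V|=81$ and $H$ has a normal subgroup $2^{1+4}\rtimes C_5$ of index at most $4$. This subgroup has $13$ classes, and the stabilizer of a non-zero vector in $H$ has order at most $8$. So $k(VH)\le52+8<81$, a contradiction.
\item $H\le\operatorname{\Gamma L}(1,q)$ with $q=|V|$. If $H$ is linear over $\FF_q$, then $VH=\operatorname{AGL}(1,q)$. Otherwise some Singer element $h$ induces a field automorphism of order $d>1$. Write $q=q_0^d$. The order of $h$ divides $d(q_0-1)<q-1$, so $h$ fixes a non-zero vector. Then $h$ has order $d$ and its support has size $q_0^{d-1}$. Hence $q_0^{d-1}-1=d$ and $q\in\{8,9\}$. Transitivity gives $H=\operatorname{\Gamma L}(1,q)$.
\end{itemize}

In general we use induction on the number of prime divisors of $|N|$. Let $N=N_p\times N_{p'}$, $H_1:=\C_H(N_{p'})$ and $Y:=N_pH_1$. Then $|N|\le k(Y)k(NH/Y)\le|N_p||N_{p'}|$ by \cite[Theorem~1]{Sambale}. So $H_1$ acts extremally on $N_p$ and $H/H_1$ acts extremally on $N_{p'}$. By \cite{Gallagher}, equality also implies that $H$ fixes every class of $Y$. Thus $H$ centralizes $\C_{N_p}(H_1)$ and normalizes each affine factor of $Y$. A linear map which normalizes one of the linear groups in \eqref{list} and fixes all its classes belongs to that group. Therefore $H=H_1\times\C_H(N_p)$, and the claim follows.
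\end{proof}

For a $\pi$-block of a $\pi$-separable group with $k(B)=|D|$, the reduction in \cite[Section~4]{Sambale} ends with a coprime semidirect product $D\rtimes H$ having $|D|$ classes. Theorem~\ref{equal} lists all these groups.

\section{Weights}

We refer to \cite{AKO,Linckelmann} for fusion systems. Let $B$ be a block of $G$ with maximal Brauer pair $(D,e_D)$, subpairs $(R,e_R)$ and fusion system $\cF=\cF_B$. For an $\cF$-centric subgroup $R$ let $H_R:=\Out_\cF(R)$, and let $\alpha_R$ be its K\"ulshammer--Puig class. For $X\le H_R$ let $z(X)$ be the number of projective simple modules of the $\alpha_R$-twisted group algebra of $X$.

By \cite{AWC}, the number $l(b)$ of Brauer characters of any block $b$ equals the number of conjugacy classes of $b$-weights. We insert this into Brauer's formula $k(B)=\sum_{(u,b_u)}l(b_u)$ and sort the weights by their $p$-subgroups. This yields (cf. \cite{KLLS})
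\begin{equation}\label{weights}
k(B)=\sum_Rk_R,\qquad k_R:=\sum_{u\in\Z(R)/H_R}z(\C_{H_R}(u)),
\end{equation}
where $R$ runs through the $\cF$-classes of centric subgroups. Put $K_R:=\C_{H_R}(\Z(R))$. Characters of defect zero lie over characters of defect zero of a normal subgroup. We apply Proposition~\ref{blocks} in a central $p'$-extension of $H_R$ to the stabilizers of such characters of $K_R$, and obtain
\begin{equation}\label{mass}
k_R\le|\Z(R)|\,z(K_R).
\end{equation}
In particular $k_R=0$ unless $\pcore_p(K_R)=1$, in which case we call $R$ \emph{relevant}. Proposition~\ref{blocks} also shows that $z(X)\le|U|$ if the $p'$-elements of $X$ act faithfully on an $\FF_pX$-module $U$, and that
\begin{equation}\label{mass2}
k_R\le(1-1/p)|R|\qquad\text{if $R$ is abelian and $|H_R|_p=p$.}
\end{equation}

\begin{Lem}\label{normal}
If $V$ is normal in $\cF$, then $B$ has as many characters as the block $e_V$ of $\N_G(V,e_V)$. If $D$ is normal in $\cF$, then $k(B)$ is the number of $\alpha_D$-regular classes of $D\rtimes H_D$.
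\end{Lem}
\begin{proof}
Both blocks have fusion system $\cF$. For centric subgroups containing $V$, their K\"ulshammer--Puig classes are computed in the same groups. For any centric $R$, the stabilizer of $R$ in $\Aut_\cF(RV)$ maps onto $\Aut_\cF(R)$ with a $p$-group as kernel. The compatibility of the K\"ulshammer--Puig classes \cite[Section~8.14]{Linckelmann} shows that $\alpha_R$ is determined by $\alpha_{RV}$. Now use \eqref{weights}. The second claim follows from K\"ulshammer's description of blocks with normal defect group.
\end{proof}

\begin{Thm}\label{abelian}
Let $p$ be any prime and let $D$ be abelian. Then $k(B)\le|D|$. Equality holds if and only if the inertial quotient $H_D$ acts extremally on $D$ and $\alpha_D$ is trivial.
\end{Thm}
\begin{proof}
By Lemmas~\ref{normal} and~\ref{matrix}, $k(B)\le k(D\rtimes H_D)\le|D|$. Suppose that equality holds. Then the action is extremal by Theorem~\ref{equal}, and all elements of $H_D$ are $\alpha_D$-regular. So the direct factors of $H_D$ commute in the corresponding central extension. These factors have trivial Schur multiplier, except for $D_8$, whose non-trivial cohomology class has only two regular classes. Hence $\alpha_D$ is trivial. The converse is clear.
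\end{proof}

\emph{From now on $p$ is odd.} We evaluate \eqref{weights} for two kinds of fusion systems. We use that the Schur multiplier of a direct power of $\SL(2,p)$ is a $p$-group, so that $z=1$ for these groups.

\begin{Lem}\label{small}
Suppose that $\pcore_p(\cF)=1$ and that $D$ has an abelian subgroup $T$ of index $p$. Then $k(B)\le\frac{14}{27}|D|$.
\end{Lem}
\begin{proof}
The group $D$ is non-abelian. With $Z:=\Z(D)$ we have $|T|=|Z||D'|$.

\emph{Case 1: $|D'|\ge p^2$.} Here $T$ is characteristic in $D$. Let $Z_2:=\{t\in T:[t,D]\le Z\}$, so that $|Z_2:Z|=|D'\cap Z|=|T:D'Z|$. By Thompson's $A\times B$ lemma, $K_D$ acts faithfully on $D/T$. So $k_D\le(p-1)|Z|$ by \eqref{mass}. Also $k_T\le(1-1/p)|T|$ by \eqref{mass2}.

Let $R\ne T,D$ be relevant, and let $x\in R\setminus T$. If $R$ is abelian, then $R=Z\langle x\rangle$. Suppose that $R$ is non-abelian. Then $\Z(R)=Z$, and $K_R$ does not normalize $R\cap T$, since otherwise $\N_T(R)$ would map into $\pcore_p(K_R)$. So $R$ has two abelian maximal subgroups and $|R:Z|=p^2$. As $Z_2$ acts trivially on $R/Z$ and on $Z$, we get $R=Z_2\langle x\rangle$ and $|Z_2:Z|=p$. The group $K_R$ embeds in $\SL(R/Z)$ and has order divisible by $p$. Thus $K_R=\SL(2,p)$ and $k_R\le|Z|$. Moreover, $Z\langle x\rangle$ is then $\cF$-conjugate to $Z_2<T$ and hence not centric.

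Since $T$ is not normal in $\cF$, some essential subgroup $R$ is of one of these two kinds. We claim that $|Z_2:Z|=p$, and may assume that $R=Z\langle x\rangle$. Two Sylow $p$-subgroups of $H_R$ intersect trivially, and each centralizes a subgroup of index $p$ of $R$. So they generate a group which acts faithfully on a quotient of $R$ of order at most $p^2$. Hence they have order $p$, as claimed.

Consequently there are $p$ classes in $D$ of subgroups $Z\langle x\rangle$. Each of them accounts for at most one relevant $R$, with $k_R\le(p-1)|Z|$ by \eqref{mass2} or by the above. Altogether,
\[\frac{k(B)}{|D|}\le\frac{p-1}{p^2}+\frac{p^2-1}{p|D'|}\le\frac{14}{27}.\]

\emph{Case 2: $|D'|=p$.} The proper centric subgroups are the $p+1$ abelian maximal subgroups. Let $R$ be essential. By \cite[Lemma~1.11]{Oliver}, $\pcore^{p'}(H_R)\cong\SL(2,p)$ and $R=R_1\times R_2$, where $\SL(2,p)$ acts trivially on $R_1$ and naturally on $R_2$. Its central involution extends to $D$, inverts $D'$ and centralizes $R_1$, where $Z=R_1\times D'$. The automorphisms of $Z$ induced by $H_D$ and trivial on $Z/D'$ form a cyclic $p'$-group. So $R_1$ does not depend on $R$ and is $H_D$-invariant. It follows that $R_1\le\pcore_p(\cF)=1$. Since there are at least two essential subgroups, $D$ is extraspecial of order $p^3$ and exponent $p$.

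Now $H:=H_D$ acts faithfully on $U:=D/Z$, and it is transitive on $Z\setminus\{1\}$. So $k_D\le k(H)+k(H\cap\SL(U))$. For $0\ne v\in U$ the stabilizer $H_v$ is cyclic. If a maximal subgroup $R$ is not essential, then only the elements $u\notin Z$ contribute to $k_R$. They give at most $\sum k(H_v)$, summed over the $H$-orbits meeting $R/Z\setminus\{0\}$. If $R$ is essential, only $u=1$ contributes, and it gives at most $|H_R:\SL(2,p)|=|H_v|$. Hence
\[k(B)\le k(U\rtimes H)+k(H\cap\SL(U))\]
and both terms are at most $p^2$. For $p=3$ the second term is at most $k(Q_8)=5$.
\end{proof}

We say that $\cF$ has \emph{linear type} if $\pcore^{p'}(\cF)\cong\pcore^{p'}(\cF')$, where $\cF'$ is the $p$-fusion system of a group $G'=\prod_j\GL(d_jw_j,q_j)$ and $d_j$ is the order of $q_j$ modulo $p$.

\begin{Lem}\label{linear}
If $\cF$ has linear type and $D$ has no abelian subgroup of index at most $p$, then $k(B)<\frac12|D|$.
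\end{Lem}
\begin{proof}
The systems $\cF$ and $\cF'$ have the same centric subgroups and the same groups $\pcore^{p'}(H_R)$. So they have the same relevant subgroups. A relevant $R$ is a radical subgroup of $\C_{G'}(\Z(R))$, which is a product of general linear groups. By \cite[Section~4]{AF}, $R$ is a direct product of basic subgroups
\[R_i=(Z_\alpha E_\gamma)\wr A_{c_1}\wr\ldots\wr A_{c_l}\le\GL(dp^n,q),\qquad n=\alpha+\gamma+\textstyle\sum c_\nu.\]
Here $(d,q)$ is one of the $(d_j,q_j)$ and $p^a=(q^d-1)_p$. The centre $Z_\alpha$ of $R_i$ is cyclic of order $p^{a+\alpha}$, $E_\gamma$ is extraspecial of order $p^{1+2\gamma}$ and exponent $p$, and $A_c$ is regular elementary abelian of order $p^c$. The multiplicity parameter of \cite{AF} equals $1$, as $R$ is centric. The $\cF'$-class of $R$ is determined by the types of the $R_i$ in each factor of $G'$. There are $2^{n+1}-1$ types for given $n$.

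These classes do not split in $\pcore^{p'}(\cF')$. Indeed, by \cite{Ruiz} the quotient of the fusion system of $\GL(dw,q)$ by $\pcore^{p'}$ is cyclic of order $d$ for $w\ge p$. On the automizer $C_d\wr\mathfrak{S}_w$ of the torus, the quotient map is the product of the coordinates. A basic subgroup is normalized by a semilinear map which induces a generator of $C_d$ on each of its $p^n$ coordinates, and this map has an image of order $d$. For $w<p$ only the torus is centric.

Next we estimate $z(K_R)$. By the Krull--Schmidt theorem, $K_R$ normalizes each $S_i:=R_i\Z(R)$, because it centralizes $R_i'\cap\Z(R)$. It acts faithfully on the sum of the modules $S_i/\Phi(S_i)\Z(R)$, which have order at most $p^{2n+1-2\alpha}$. For $n=1$ we can do better. If $R_i=Z_0E_1$, then $\SL(2,p)$ splits off as a direct factor of $K_R$ and can be ignored. If $R_i=Z_0\wr C_p$, then by Thompson's lemma it suffices to use the quotient of order $p$ of $S_i$ by its abelian maximal subgroup. So \eqref{mass} gives $k_R\le\prod_i m_i$, where
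\begin{itemize}
\item $m_i=p^a$ for $n=0$,
\item $m_i=p^{a+1}$, $p^a$, $p^{a+1}$ for the three types with $n=1$,
\item $m_i=p^{a+2n+1}$ for $n\ge2$.
\end{itemize}
The quotients $m_i/p^{ap^n}$ are $1$ for $n=0$, at most $\frac13,\frac19,\frac13$ for $n=1$, and at most $3^{2n+2-3^n}$ for $n\ge2$.

The resulting bound for $k(B)/|D|$ is a product over the factors of $G'$. The group $\GL(dw,q)$ has Sylow subgroups of order $p^{aw}(w!)_p$. It contributes $1$ if $w<p$, and at most $\frac13(1+\frac79)=\frac{16}{27}$ if $p\le w<2p$. If $w\ge2p$, it contributes at most
\[\frac19\cdot\frac32\cdot\frac98\cdot\frac32\prod_{n\ge2}\bigl(1-3^{2n+2-3^n}\bigr)^{1-2^{n+1}}<0.37.\]
By hypothesis some $w_j\ge2p$, or $w_j\ge p$ for two indices $j$. The claim follows.
\end{proof}

\section{Coprime extensions}

Let $N\unlhd G$, and let $b$ be a $G$-invariant block of $N$ with maximal Brauer pair $(P,f_P)$. Let $B$ be a block of $G$ covering $b$. If $G/N$ is a $p'$-group, we call $B$ a \emph{$p'$-extension} of $b$. By the Fong--Reynolds theorem, the invariance of $b$ is no restriction. The following lemma is essentially contained in \cite{KS}.

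\begin{Lem}\label{fusion}
If $\pcore_p(\cF_b)\ne1$, then $\pcore_p(\cF_B)\ne1$. If $B$ is a $p'$-extension of $b$, then $\pcore^{p'}(\cF_B)=\pcore^{p'}(\cF_b)$, and in particular $\pcore_p(\cF_B)=\pcore_p(\cF_b)$.
\end{Lem}
\begin{proof}
We choose the Brauer pairs such that $P=D\cap N$ and $e_Q$ covers $f_Q$ for all $Q\le P$. We have $G=\N_G(P,f_P)N$. So every morphism of $\cF_B$ between subgroups of $P$ is an automorphism of $\cF_b$ followed by a morphism of $\cF_b$. Hence the abelian group $\Z(\pcore_p(\cF_b))$ is strongly closed, and therefore normal, in $\cF_B$.

Now let $G/N$ be a $p'$-group. The group of automorphisms of $Q$ induced by $\N_G(Q,f_Q)$ contains $\Aut_{\cF_B}(Q)$, and it contains $\Aut_{\cF_b}(Q)$ as a normal subgroup of $p'$-index. A $p$-element of $\N_N(Q,f_Q)$ centralizes the $p'$-group $\C_G(Q)/\C_N(Q)$. It therefore fixes every block of $\C_G(Q)$ covering $f_Q$. Thus both automizers have the same $\pcore^{p'}$. These groups determine $\pcore^{p'}$ of the fusion system \cite[Section~I.7]{AKO}.
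\end{proof}

Let $G[b]\unlhd G$ be Dade's group of all elements which induce inner automorphisms of the block algebra $b$. It contains $N\C_G(N)$ and fixes all characters of $b$. We need two facts from \cite{Dade,Murai}.
\begin{enumerate}[(D1)]
\item Each block of $G[b]$ covering $b$ is covered by only one block of $G$.
\item If $G[b]/N$ is a $p'$-group, then restriction maps the characters of each block of $G[b]$ covering $b$ bijectively onto $\Irr(b)$.
\end{enumerate}

\begin{Lem}\label{crude}
Let $B$ be a $p'$-extension of $b$ and $X:=G/G[b]$. Then $k(B)\le|X|k(b)$. Suppose that $T=\C_P(T)$ is the only abelian subgroup of its order in $P$. Let $W$ and $W_0$ be its automizers in $\cF_b$ and $\pcore^{p'}(\cF_b)$. Then $X$ has a normal subgroup $X_0$ which embeds in $\operatorname{Hom}(W/W_0,\mathbb{C}^\times)$, and $X/X_0\cong\widehat W/W$ for some $\widehat W\le\Aut(T)$ normalizing $W$ and $W_0$.
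\end{Lem}
\begin{proof}
The inequality follows from (D2). Let $C$ be the stabilizer of $f_P$ in $\C_G(P)$. By \cite[Theorem~3.13]{Murai}, $G[b]\le NC$ and $X_0:=NC/G[b]$ embeds in the character group of $\Out_{\cF_b}(P)$. The character attached to $g\in C$ has as its kernel the inertial quotient of a block of $N\langle g\rangle$ covering $b$. By Lemma~\ref{fusion} it factors through $\cF_b/\pcore^{p'}(\cF_b)\cong W/W_0$. Let $\widehat W$ be generated by $W$ and the automorphisms induced by $\N_G(P,f_P)$. A $p'$-automorphism of $P$ which is trivial on $T$ is trivial. So the Frattini argument gives $G/NC\cong\widehat W/W$.
\end{proof}

\begin{Lem}\label{hall}
Suppose that $G/N=V\rtimes H/N$, where $V$ is a $p$-group on which the $p'$-group $H/N$ acts faithfully. Then $k(B)\le|V|k(B_H)$ for every block $B_H$ of $H$ covering $b$.
\end{Lem}
\begin{proof}
We choose representatives $\theta$ of the $G$-orbits on $\Irr(b)$ such that $G_\theta/N=V_\theta\rtimes H_\theta/N$. Let $C_\theta/N$ be the centralizer of $V_\theta$ in $H_\theta/N$. By \cite[Theorem~3]{Robinson}, every subgroup of $G_\theta/C_\theta$ has at most $|V_\theta|$ classes. So at most $|V|$ characters of $G_\theta$ lie over any $\eta\in\Irr(C_\theta|\theta)$. It suffices to find a character of $B_H$ over each $\eta$, because that character determines $(\theta,\eta)$ up to conjugacy.

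The group $(C_\theta\cap G[b])/N$ centralizes $V\cap G[b]/N\le V_\theta$ and the quotient of $V$ by this subgroup. Hence $C_\theta\cap H[b]=N$. Let $\kappa\in\Irr(H[b]|\theta)$ lie in a block covered by $B_H$. By Mackey's formula, $\eta^H$ and $\kappa^H$ have a common constituent. It lies in $B_H$ by (D1).
\end{proof}

\section{Quasisimple groups}

Put $\sigma:=1.84$, and let $\mathcal{P}(x)$ be the generating function of the partitions. As usual, $\SL(w,-q)$ stands for $\operatorname{SU}(w,q)$. We first deal with one family of blocks.

\begin{Lem}\label{psl}
Let $p$ divide $w\ge2p$ and $q-\epsilon$, where $\epsilon=\pm1$. Then the principal block $b$ of $\PSL(w,\epsilon q)$, with defect group $P$, satisfies $2\sigma(p-1)^2k(b)\le|P|$.
\end{Lem}
\begin{proof}
Let $m:=(q-\epsilon)_p$ and $p^\mu:=(w,m)$. Then $|P|=m^{w-1}(w!)_p/p^\mu$. Define $g(n)$ by
\[\sum g(n)x^n=\mathcal{P}(x)^m\prod_{i\ge1}\mathcal{P}(x^{p^i})^{m-m/p}.\]
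The count for $\SL(w,\epsilon q)$ in \cite[Theorem~5.1]{Malle} gives
\[\rho:=\frac{k(b)}{m^{w-1}}\le m^{-w}\Bigl(g(w)+\sum_{i=1}^\mu p^{2i}g(w/p^i)\Bigr).\]
We need $2\sigma(p-1)^2\rho\le(w!)_p/p^\mu$. The right-hand side is at least $p$. For $p=3$ and $w\ge9$ it is at least $9$, and at least $27$ if $m=3$.

The series is less than $57$ at $x=2/m$ if $m\ge5$, and at $x=1/2$ if $m=3$. For $w\ge9$ this yields $\rho\le60\cdot2^{-w}$ and $\rho\le1.7$ respectively, which suffices. Let $w=6$, so that $p=3$. Then $g(6)$ and $g(2)$ are polynomials in $m$ with non-negative coefficients and degree at most $6$. For $m=9$ they equal $14040$ and $54$. So $\rho<0.03$ for all $m\ge9$. Finally, $k(b)$ depends only on $p$, $w$ and $m$ by Jordan decomposition. For $m=3$ we get $k(b)\le k(\operatorname{PSU}(6,2))=46$, and $8\sigma\cdot46<3^6$.
\end{proof}

\begin{Prop}\label{simple}
Let $L$ be quasisimple with $p\nmid|\Z(L)|$. Let $b$ be a block of $L$ with defect group $P\ne1$ and $\pcore_p(\cF_b)=1$. Then $k(B)\le|P|/\sigma$ for every $p'$-extension $B$ of $b$.
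\end{Prop}
\begin{proof}
By Lemmas~\ref{small} and~\ref{fusion} we may assume that $P$ has no abelian subgroup of index at most $p$. We then call $P$ \emph{large}. In particular $|P|\ge p^5$. The group $X$ of Lemma~\ref{crude} is a section of $\Out(L)$, and it suffices to show that $\sigma|X|k(b)\le|P|$. We use the classification of the finite simple groups.

\emph{Step 1: Sporadic groups and exceptional covers.} The only exceptional covers of groups of Lie type to be considered are $2.\operatorname{PSU}(6,2)$, $2.F_4(2)$ and $2.{}^2E_6(2)$. In all cases $|X|\le2$ and $k(b)\le194$ by \cite{Atlas}. This suffices unless $|P|=3^5$. In the character tables of these groups, the only such block is the principal block of $J_3$, and $k(J_3)=21$.

\emph{Step 2: Alternating groups.} Here $b$ has weight $w\ge2p$, so $|P|\ge p^{w+2}$, and $|X|\le2$. For ordinary and for spin blocks, $k(b)$ is at most twice the number of $p$-tuples of partitions of total size $w$. That number is at most $p^w$ (see \cite{Olsson}), and $4\sigma<p^2$.

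\emph{Step 3: Defining characteristic.} Let $L$ be defined over $\FF_q$ with $q=p^f$. Let $r$ be the rank and $\nu$ the number of positive roots, so that $|P|=q^\nu$. Since $P$ is not normal in $\cF_b$, the $BN$-rank is at least $2$. By \cite{FG}, $k(L)\le27.2q^r$. This suffices if $\nu-r\ge6$, and for $G_2(q)$ with $q\ge5$. In types $A_3$ and ${}^2A_3$ with $q\ge5$ we use $k(L)\le8.26q^3$ from \cite{FG}. For $q=3$ these three types have $k(b)\le29$, $|X|\le8$ and $|P|=3^6$. In types $A_2$ and $B_2$ we have $f\ge2$, as $P$ is large. Then the bounds $k(\SL(3,q))\le q^2+q+8$ and $k(\Sp(4,q))=q^2+5q+10$ suffice.

\emph{Step 4: Cross characteristic.} We regard $b$ as a block of $\bG^F/Z$, where $\bG$ is simple and simply connected and $Z:=\pcore_p(\Z(\bG^F))$. Let $s\in\bG^{*F}$ be its semisimple $p'$-label, and let $\bC:=\C^\circ_{\bG^*}(s)$. Since $P$ is large, $\bG^F$ is a classical group, or $p=3$ and $\bG$ has type $F_4$, $E_6$, $E_7$ or $E_8$, or $p=5$ and $\bG$ has type $E_8$.

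Suppose that $\bG$ has type $B_n$, $C_n$ or $D_n$. By \cite[Theorem~1.4]{En13}, $\cF_b$ is the fusion system of a $p'$-extension of a unipotent block of a group dual to $\bC$. Up to an isogeny of $2$-power degree, this group is a product of tori and classical groups. Consider a unipotent block of a classical group, with defect group $Q$ and natural module $U$. Its subpairs are determined by the core of the block \cite{Broue,FS}. So its fusion system lies between that of the isometry group of $[U,Q]$ (the general linear group in the linear case) and that of a normal subgroup of $p'$-index. By \cite[Theorem~A and Proposition~A.3]{BMO12} it has linear type. Hence $\cF_B$ has linear type, and Lemma~\ref{linear} applies. The same description holds for the unipotent blocks of $\SL(n,\epsilon q)$ with $p\nmid(n,q-\epsilon)$, after adding the direct factor $\pcore_p(\Z(\GL(n,\epsilon q)))$. Such a factor does not change $k(B)/|P|$.

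For the other types, let $\bM$ be dual to the smallest Levi subgroup containing $\bC$. By \cite[Theorem~7.7]{BDR}, $b$ has the same fusion system and the same number of characters as a $p'$-extension $c$ of a block $c_0$ of $\bM^F/Z$ with label $s$. The theorem applies since $\C_{\bG^*}(s)/\bC$ is cyclic. As $\pcore_p(\cF_b)=1$, we have $\Z(\bM)^F_p=Z$. Put $M_1:=[\bM,\bM]^F$.

Suppose that $\Z(M_1)$ is a $p'$-group. Then $M_1$ has $p'$-index in $\bM^F/Z$, and $c$ is a $p'$-extension of a product of isolated blocks of simply connected groups. Isolated blocks in type $A$ are unipotent. If all factors are classical, Lemma~\ref{linear} applies as above. Otherwise $\bG$ is exceptional, and either $\bM=\bG$, or $p=3$ and one factor has type ${}^3D_4$, $E_6$ or $E_7$. The other factors then have cyclic Sylow $3$-subgroups, so their blocks have defect zero. This excludes ${}^3D_4$, as $P$ is large. It also excludes a factor $A_1$ next to $E_6$. So $[\bM,\bM]$ is simple of exceptional type and $\Z^\circ(\bC)^F$ is a $p'$-group. These blocks are treated in Step~6.

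Suppose that $1\ne\Z(M_1)_p\le Z$. If $\bG$ has type $A$, then $\Z(M_1)_p$ consists of scalars, so $M_1$ has a single factor, acting on the whole natural module. If $\bG$ has type $E_6$, then $\bM=\bG$ or $\bM$ has type $A_5$, because $P$ is large and $|Z|=3$. The case $\bM=\bG$ of type $E_6$ is also left to Step~6.

\emph{Step 5: $M_1=\SL(w,\epsilon q_1)$ with $p\mid(w,q_1-\epsilon)$ and $w\ge2p$.} Up to a linear character, $c_0$ is the principal block. Let $T\le P$ come from the diagonal torus. Here and in Step~6, every abelian $p$-subgroup $S\ne1$ of the Weyl group satisfies $|T:\C_T(S)|>|S|$, so $T$ is the only abelian subgroup of its order in $P$ (cf. \cite[Proposition~5.13]{BMO19}). By \cite{OR}, the fusion system of $\PSL(w,\epsilon q_1)$ has no proper normal subsystem of $p'$-index. So $W_0=\mathfrak{S}_w$ in Lemma~\ref{crude}, and a $p'$-extension of $W_0$ in $\Aut(T)$ is generated by $W_0$ and scalars. Two applications of that lemma give
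\[k(B)\le(p-1)k(b)=(p-1)k(c)\le(p-1)^2k(c_0).\]
Let $b_1$ be the principal block of the image of $M_1$ in $\bM^F/Z$, with defect group $P_1$. The quotient by this image is abelian, and its $p'$-part induces no new automorphisms of $T$. So Lemma~\ref{crude} gives $k(c_0)\le|P:P_1|k(b_1)$. Now use Lemma~\ref{psl}.

\emph{Step 6: Exceptional groups.} By \cite{En00} and \cite[Theorem~1.2]{KM}, the isolated blocks are labelled by $e$-cuspidal pairs, where $e$ is the order of $q$ modulo $p$. The defect group is an extension of an abelian group $T$ by a Sylow subgroup of the relative Weyl group $W$. So $p^2$ divides $|W|$, and this forces $e\le2$. The cases $e=1$ and $e=2$ differ by the sign of $q$, so let $e=1$. Put $m:=(q-1)_p$.

The tables in \cite{En00,KM} leave the following blocks. For $p=3$ there is the unipotent block of $E_8(q)$ above the cuspidal character of $D_4$. It has $W=W(F_4)$ and $|T|=m^4$, and we call it the \emph{$D_4$-block}. All the others have maximal defect in their series. For them $[\bC,\bC]^F$ has type $E_6$ or $A_5A_1$ inside $E_6(q)$, or one of the types in the table below.

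Let $U$ be the number of $\bC^F$-classes of pairs $(t,\lambda)$, where $t\in\bC^F$ is a $p$-element and $\lambda$ is a unipotent character of $\C^\circ_\bC(t)^F$. For the $D_4$-block put $U:=k(b)$ instead. We claim that $k(B)\le\tau U$, with the following bounds.
\[
\begin{array}{c|l|c|c|c}
p&\text{type}&|P:T|&\tau&U/|T|\le\\\hline
3&F_4,\ {}^2E_6,\ D_4\text{-block}&9&4&87/81\\
3&D_8,\ D_5A_3,\ A_4^2,\ A_7A_1,\ A_7,\ D_6A_1,\ A_3^2A_1&9&8&1/2\\
3&E_7,\ E_7A_1,\ E_8&\ge81&4&10.4\\
5&E_8&25&4&3.3
\end{array}
\]
In each row $\sigma\tau U\le|P|$, as required.

We first verify $\tau$. If $\bG$ is not of type $E_7$, then $X$ is cyclic and $k(b)\le U$ by Jordan decomposition, so $k(B)\le|X|U$. In type $E_7$, let $X_1\unlhd X$ come from the diagonal automorphisms. These have at most $U$ orbits on the characters of the series, and each orbit lies under at most two characters of the corresponding block above $b$. So $k(B)\le2|X:X_1|U$, where $X/X_1$ is cyclic.

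The group $W$ is generated by involutions, so $X_0$ has exponent at most $2$. The group $\widehat W$ permutes the reflections of $W$. So $\widehat W/W$ arises from scalars on the irreducible components and from graph automorphisms. It is trivial in the third row. Its exponent is at most $2$, except that it may be $4$ for $A_4^2$ and $A_3^2A_1$ inside $E_8$. (For $A_3^2A_1$ inside $E_7$, the reflection subgroup has index $2$ in $W$.) Finally, $X_0=1$ for the types $F_4$, ${}^2E_6$ and $E_6$, because these groups have simple $3$-fusion systems \cite{OR}. This gives the values of $\tau$.

To estimate $U$, let $\mathcal{N}$ be the number of $\bC^F$-classes of pairs consisting of an $F$-stable maximal torus and a rational $p$-element in it. So $\mathcal{N}$ is the sum, over the $F$-classes $w$ of the Weyl group of $\bC$, of the number of orbits of the centralizer of $w$ on $(T_w^F)_p$. For the centralizers which occur, the number of unipotent characters is at least the number of $F$-classes of the Weyl group and at most $\frac32$ times that number. In type $A$ the two numbers agree. Hence $\mathcal{N}\le U\le\frac32\mathcal{N}$, and $U=\mathcal{N}$ in type $A$.

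In the first two rows, $\mathcal{N}/|T|$ does not increase with $m$. Indeed, by Burnside's lemma $\mathcal{N}$ is a positive combination of the $3$-parts of the orders of the cokernels of $wF-1$ on $Y/(w'-1)Y$. Here $Y$ is the character lattice and $w'$ commutes with $wF$. The $3$-torsion of $Y/(w'-1)Y$ has exponent at most $3$, since elements of order $9$ occur only in $W(E_6)$, with characteristic polynomial $\Phi_9$. So each term is a constant times a power of $m$ not exceeding $|T|$.

Hence let $m=3$. In type $A_{n-1}$ we have $U=g(n)/3$, with $g$ as in Lemma~\ref{psl}. In type $D_n$, $U$ is the coefficient of $x^n$ in
\[(2+x+4x^2+5x^3+14x^4+20x^5+42x^6+65x^7+120x^8+\cdots)\,\mathcal{P}(x)\mathcal{P}(x^3).\]
For $A_1$, $A_3$, $A_4$, $A_7$, $D_5$, $D_6$, $D_8$ we get $U=3$, $19$, $42$, $357$, $84$, $175$, $630$ respectively. This gives the second row. The groups $F_4$ and ${}^2E_6$ have three classes of elements of order $3$ and two of order $9$. Here $\mathcal{N}$ equals $25+10+10+9+2+2$ and $25+11+9+9+2+2$ respectively, that is $58$, and $\frac32\cdot58=87$.

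For the $D_4$-block we use \cite[Th\'eor\`eme~B]{En00} (see also \cite{KM23}). Apart from at most $13$ cuspidal unipotent characters, its characters correspond to pairs $(t,\lambda)$ with $\lambda$ in the Harish-Chandra series above the cuspidal character of $D_4$ or above ${}^3D_4[-1]$. We count them by the characters of the relative Weyl groups in the centralizers of $t$. The result is at most the number $\mathcal{N}$ for $F_4$, since $W(F_4)$ acts on the centre of the Levi subgroup by its reflection representation. As $58+13<87$, the first row holds.

In types $E_6$, $E_7$ and $E_8$ there are $25$, $60$ and $112$ classes $w$. If the fixed space of $w$ has codimension $j$, then
\[|T_w^F|_p\le|T|\,m^{-j}p^{\lfloor j/(p-1)\rfloor}.\]
There are one, one and two classes with $j=0,1,2$. For $p=3$, the sum of the $|T_w^F|_3/|T|$ is therefore at most $8$ for $E_7$ and $13.8$ for $E_8$. Since $-1\in W$, there are at most $(|T_w^F|_3+1)/2$ orbits for each $w$. A factor $A_1$ multiplies $U$ by $(m+3)/2\le m$. This gives the third row. For $p=5$ the sum is at most $2.15$, which gives the last row.

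It remains to treat $E_6(q)$ with $|Z|=3$. In type $A_5A_1$, Lemma~\ref{crude} gives $|X|\le2\cdot4$. The characters trivial on $Z$ belong to the elements $t$ in the derived subgroup of $\bG^{*F}$. So $k(b)$ is at most $m$ times the number of characters in the principal block of $\PSL(6,q)$, and $|P|=m\,|\PSL(6,q)|_3$. Now Lemma~\ref{psl} applies.

For the principal block we have $|X|\le2$ and $|P|=27m^6$. If $m=3$, then $k(b)\le k({}^2E_6(2))=126$. Let $m\ge9$. The centralizers of the elements $t$ have at most three components, so $k(b)\le9\cdot\frac32\mathcal{N}$. The class $w=1$ contributes at most $m^6/9$ orbits. Hence
\[\mathcal{N}\le m^6\Bigl(\frac19+\frac19+\frac1{81}+\frac1{27}+\frac{21}{243}\Bigr)<0.36\,m^6,\]
and $\sigma|X|k(b)<18m^6$.
\end{proof}

\begin{Cor}\label{product}
Let $L_1,\ldots,L_t$ be commuting normal subgroups of $G$ whose product has $p'$-index. Suppose that $B$ covers blocks $b_i$ of $L_i$ as in Proposition~\ref{simple}, with defect groups $P_i$. Then $k(B)\le\prod_i(|P_i|/\sigma)$.
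\end{Cor}
\begin{proof}
We use induction on $t$. Let $N:=L_2\cdots L_t$ and $b':=b_2\otimes\ldots\otimes b_t$. Put $K:=G[b_1\otimes b']=G[b_1]\cap G[b']$. We may assume that $b_1$, $b'$ and the block $B_K$ of $K$ covered by $B$ are $G$-invariant.

For $\xi\in\Irr(b')$, the characters of $B$ over $\xi$ are partitioned into \emph{$\xi$-blocks} \cite{Rizo}. Under the Clifford correspondence and an isomorphism of character triples, a $\xi$-block becomes a block of a central extension $G^*$ of $G_\xi/N$. We can choose a $p'$-group as kernel, because $L_1N/N$ contains a Sylow $p$-subgroup of $G_\xi/N$. This block is a $p'$-extension of $b_1$, viewed as a block of a central quotient of $L_1$. So a $\xi$-block has at most $|P_1|/\sigma$ characters. Similarly, for fixed $\theta\in\Irr(b_1)$, a $\theta$-block $\mathcal{Y}$ in $B$ has at most $\prod_{i\ge2}(|P_i|/\sigma)$ characters by induction. It suffices to show that each $\xi$-block $\mathcal{X}$ in $B$ meets $\mathcal{Y}$.

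By (D2), $B_K$ has a unique character $\kappa$ over $\theta\otimes\xi$. Both $\mathcal{X}$ and $\mathcal{Y}$ contain characters over $\theta\otimes\xi$, and hence over $\kappa$. By (D1) applied in $G^*$, there is $\eta_1\in\Irr(G[b_1]|\kappa)$ such that all constituents of $\eta_1^G$ lie in $\mathcal{X}$. Likewise all constituents of $\eta_2^G$ lie in $\mathcal{Y}$ for some $\eta_2\in\Irr(G[b']|\kappa)$. By Mackey's formula $[\eta_1^G,\eta_2^G]>0$.
\end{proof}

\section{Non-abelian defect groups}

Let $c:=16/27$. This constant comes from the following two lemmas.

\begin{Lem}\label{symp}
Let $S\ne0$ be a symplectic space over $\FF_p$ and $X\le\Sp(S)$ a $p'$-group. Then $k(SX)+(p-1)k(X)\le cp|S|$. In particular $k(X)\le c|S|$.
\end{Lem}
\begin{proof}
Write $n:=k(SX)$, $k:=k(X)$ and $s:=|S|$, so that $k<n\le s$.

Let $p\ge5$. The group $Y:=X\FF_p^\times$ contains $X$ with index $j\in\{p-1,(p-1)/2\}$, and $jk=k(Y)\le s$. So $n+(p-1)k\le3s$, and even $n+(p-1)k\le2s$ if $j=p-1$. This suffices unless $p=5$ and $j=2$. In that case we count the characters which are non-trivial on $S$ and get $n-k\le2(k(SY)-k(Y))\le2s-4k$. Hence $n+4k\le2s+k\le\frac52s$.

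Let $p=3$. If $s=9$, then $X\le Q_8$ and $(n,k)$ is $(9,1)$, $(6,2)$, $(6,4)$ or $(6,5)$. Let $s\ge81$. We may assume that $k>7s/18$, so $k\ge32$. By Lemma~\ref{gauss}(iii), the matrix of Lemma~\ref{matrix} has integral entries. After changing the signs of rows and columns, each entry $a$ is congruent to $1$ modulo $3$, and so $a^2+a\ge2$. The squares of the entries add up to $ks$. The sum of the columns has norm $\sqrt{ks}$, so the entries add up to at most $\sqrt{nks}$. Thus $2nk\le ks+\sqrt{nks}$ and $2n\le s(1+1/\sqrt{32})$. Hence $n+2k<3n<\frac{16}9s$.
\end{proof}

\begin{Lem}\label{classtwo}
Let $E$ be a $p'$-group of automorphisms of the $p$-group $D$. If $D'\le\Z(D)$ and $D'$ is a minimal normal subgroup of $DE$, then $k(DE)\le c|D|$.
\end{Lem}
\begin{proof}
Let $A:=D/D'$ and $1\ne\lambda\in\Irr(D')$. Let $R$ be the radical of the form $\lambda([x,y])$ on $A$. The group $X:=\C_{E_\lambda}(R)$ acts faithfully on the symplectic space $S:=A/R$. As an $E_\lambda$-set, $\Irr(D|\lambda)$ is isomorphic to $\Irr(R)$ by Glauberman's lemma. So $\sum_{\mu\in\Irr(R)/E_\lambda}k(E_{\lambda,\mu})$ characters of $DE$ lie over $\lambda$. By Proposition~\ref{blocks}, applied to the stabilizers of the characters of $X$, this is at most $|R|k(X)\le c|A|$.

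If $E$ acts non-trivially on $D'$, then it has at most $(|D'|-1)/2$ orbits of such $\lambda$. Hence
\[k(DE)\le|A|\bigl(1+c(|D'|-1)/2\bigr)\le\tfrac13(1+c)|D|<c|D|.\]
Otherwise $|D'|=p$, and $R$ and $X$ do not depend on $\lambda$. We have $[A,X]\cong[S,X]$, and $E/X$ acts faithfully on $A/[A,X]$. The normal subgroup $[A,X]X$ of $AE$ then shows that $k(AE)\le|R|k(SX)$. Thus $k(DE)\le|R|\bigl(k(SX)+(p-1)k(X)\bigr)\le c|D|$.
\end{proof}

The group $3^{1+2}_+\rtimes Q_8$ has a single $3$-block and $6+2\cdot5=16$ irreducible characters. So the following result is best possible.

\begin{Thm}\label{main}
Let $p$ be odd, and let $B$ be a $p$-block of a finite group $G$ with non-abelian defect group $D$. Then $k(B)\le\frac{16}{27}|D|$.
\end{Thm}
\begin{proof}
Let $B$ be a counterexample with $|D|$ minimal, and let $\cF:=\cF_B$. By Theorem~\ref{abelian} and minimality, all blocks of smaller defect satisfy Brauer's inequality.

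\emph{Step 1: $\pcore_p(\cF)=1$.} Otherwise let $V$ be a minimal non-trivial normal subgroup of $\cF$. It is elementary abelian. By Lemma~\ref{normal} we may assume that $V\unlhd G$ and that $B$ is the unique block covering a $G$-invariant block $e$ of $K:=\C_G(V)$. Let $\overline e$ be the corresponding block of $K/V$. Consider the pairs $(\lambda,\beta)$, where $\lambda\in\Irr(V)$ and $\beta$ is a block of $G_\lambda/V$ covering $\overline e$. By Proposition~\ref{blocks} there are at most $|V|$ classes of pairs. The defect groups of $\beta$ are conjugate to subgroups of $D/V$. We claim that
\begin{equation}\label{clifford}
k(B)\le\sum_{(\lambda,\beta)}k(\beta).
\end{equation}
The group $Y:=G_\lambda/\ker\lambda$ has the central subgroup $Z:=V/\ker\lambda$, and a unique block $\widetilde\beta$ of $Y$ dominates $\beta$. By Clifford theory we must show that $\widetilde\beta$ has at most $k(\beta)$ characters over $\lambda$. By Brauer's second main theorem, their span decomposes according to the classes of $p$-elements $uZ$ of $Y/Z$. Let $\C_{Y/Z}(uZ)$ permute the irreducible Brauer characters of $\C_Y(u)$ in blocks inducing to $\widetilde\beta$. The summand for $uZ$ is an eigenspace of this permutation module. Its dimension is at most the number of orbits, which is the dimension obtained for the trivial character of $Z$. This proves \eqref{clifford}.

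Suppose that $V\nleq\Z(D)$. Put $A:=\Irr(V)^D$, so that $|A|\le|V|/p$, and put $N:=\N_G(D,e_D)$. By Brauer's first main theorem and the Fong--Reynolds theorem, the classes of pairs in which $\beta$ has defect groups of order $|D:V|$ inject into the $N$-classes of pairs $(\lambda,\beta_0)$, where $\lambda\in A$ and $\beta_0$ is a block of $N_\lambda/V$ covering the image of $e_D$. A $p'$-element which centralizes $A$ and $D/V$ centralizes $D/[V,D]$, and hence $D$. So the image of $e_D$ is covered by a unique block of $\C_N(A)/V$. By Proposition~\ref{blocks} there are at most $|A|$ such classes. All other $\beta$ satisfy $k(\beta)\le|D:V|/p$. Hence $k(B)/|D|\le\frac1p+(1-\frac1p)\frac1p\le\frac59<c$.

Thus $V\le\Z(D)$. If $D/V$ is non-abelian, then each $\beta$ has defect group $D/V$ or a smaller defect. So $k(\beta)\le c|D:V|$, and \eqref{clifford} gives $k(B)\le c|D|$. Hence $D/V$ is abelian. Then $1<V<D$ is a central series of strongly closed subgroups, so $D$ is normal in $\cF$ \cite[Section~I.4]{AKO}. By minimality $V=D'$. Now Lemmas~\ref{normal} and~\ref{classtwo} give a contradiction.

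\emph{Step 2: The components.} Among all counterexamples with minimal $|D|$ we choose one with $|G:\Z(G)|$ minimal. By Step~1, $\pcore_p(G)=1$. By Fong's reductions \cite[Section~6.8]{Linckelmann}, $B$ covers only one block of each normal subgroup, and this block has positive defect unless the subgroup is central. So the generalized Fitting subgroup is $N=\Z(G)L_1\cdots L_t$, where $t\ge1$, $\Z(G)$ is a $p'$-group and the $L_i$ are quasisimple. The blocks $b_i$ of $L_i$ covered by $B$ have positive defect, and $\pcore_p(\cF_{b_i})=1$ by Lemma~\ref{fusion}. Let $P:=D\cap N$.

Let $M$ be the intersection of the $\N_G(L_i)$. Then $M/N$ embeds in $\prod\Out(L_i/\Z(L_i))$. As $p$ is odd, the known structure of these groups shows that the upper $p$-series of $M/N$ has the form
\[N\le N_1\le N_2\le N_3\le M,\]
where the quotients are $p'$-, $p$-, $p'$- and $p$-groups in this order. All terms are normal in $G$, so their blocks under $B$ are invariant and $|D\cap M|=|P||M:N|_p$. Let $H/N_1$ be a complement of $N_2/N_1$ in $N_3/N_1$. It acts faithfully on $N_2/N_1$ by the Hall--Higman lemma. Let $B_M$ be the block of $M$ under $B$, and let $B_H$ be a block of $H$ covering the block of $N_1$. Lemma~\ref{hall} and Corollary~\ref{product} give
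\[k(B_M)\le|M:N_3||N_2:N_1|\,k(B_H)\le|M:N|_p|P|\sigma^{-t}\le|D|\sigma^{-t}.\]

Finally, $G/M\le\mathfrak{S}_t$. A subgroup of $\mathfrak{S}_t$ has at most $3^{(t-1)/2}$ classes if $t\ne2$ by \cite{Maroti}, and at most $2$ if $t=2$. By Gallagher's inequality,
\[\frac{k(B)}{|D|}\le\max\Bigl\{\frac1\sigma,\frac2{\sigma^2}\Bigr\}<\frac{16}{27}.\]
This contradiction completes the proof.
\end{proof}

Theorems~\ref{abelian} and~\ref{main} combine to the following.

\begin{Cor}\label{final}
Let $p$ be odd, and let $B$ be a $p$-block of a finite group with defect group $D$. Then $k(B)\le|D|$. Equality holds if and only if $D$ is abelian, the inertial quotient acts extremally on $D$ and the K\"ulshammer--Puig class is trivial.
\end{Cor}

\end{document}
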